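\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[text={6.0in,8.6in},centering,letterpaper]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\org}{\mathbf{0}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ri}{\rho_{\mathrm{irr}}}
\newcommand{\rmax}{\rho_{\max}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{Invasion of Square Lattices from Random Initial Data:\\ Pinned Directions, Critical Densities and Metastability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the bistable Nagumo equation on $\Z^2$ with random initial data in which the favoured state occurs at a low density $p$. We show that, apart from two threshold values of the detuning parameter, the dynamics fall into three classes that are determined by the directions in which planar fronts are pinned. If no direction is pinned, the favoured state invades in a time polynomial in $1/p$. If only rational directions are pinned, no localized initial condition invades, but every positive density does. Outside a discrete set of parameters the invasion time is then $\exp(\Theta(p^{-\alpha}))$, for an integer $\alpha$ that we characterize. If an irrational direction is pinned, low densities never invade. The results hold for general bistable nonlinearities at every coupling strength and need no spectral or genericity assumptions.
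\end{abstract}

\section{Introduction}
\label{sec:int}

Travelling fronts are studied in the hope that they organize the behaviour of solutions that look nothing like a front. In this paper we examine this hope for the Nagumo lattice differential equation (LDE)
\begin{equation}
\label{eq:lde}
\dot u_{ij}=u_{i+1,j}+u_{i-1,j}+u_{i,j+1}+u_{i,j-1}-4u_{ij}+g(u_{ij};\rho),\qquad (i,j)\in\Z^2 .
\end{equation}
Here $g$ is bistable, the standard example being
\begin{equation}
\label{eq:cubic}
g(u;\rho)=\kappa\,u(1-u)\big(u-\tfrac12+\rho\big),\qquad \kappa>0,\quad 0<\rho<\tfrac12 .
\end{equation}
The detuning parameter $\rho$ measures the energetic advantage of the state $1$ over the state $0$. We place the state $1$ on a sparse random set of sites, which we call seeds. We then ask whether it takes over the lattice and how long this takes.

For the PDE $u_t=\Delta u+g(u)$ the answer is simple. Any sufficiently large patch of the favoured state spreads at a positive speed \cite{AW}, and random data contain such patches. On the lattice this argument breaks down, because fronts can be pinned.

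\subsection*{Pinning of Planar Fronts}

In every direction $e\in S^1$, the LDE \eqref{eq:lde} has a monotone planar front with a unique speed \cite{MPB}. This speed vanishes for $\rho$ below a threshold $\rho_*(e)$, which is often positive \cite{Keener}. The threshold depends on the direction in a rough fashion. It can jump upwards at rational directions, an effect known as crystallographic pinning \cite{CMPVV,HMP}. Recent explicit computations of pinning regions can be found in \cite{FLLW,HSV}.

Hoffman, Hupkes and Van Vleck \cite{HHV} studied the stability of fronts that travel in rational directions under small localized perturbations. The question that motivated them is broader: how far does the direction-dependent slowing of planar fronts control solutions that are not planar? On the basis of numerical experiments, they suggested that the lattice axes govern a large class of initial data. Later work has treated obstacles \cite{HHVobs}, corners \cite{HM} and large deformations of a front \cite{JH1,JH2}. Each of these papers starts from a planar front that moves. We are not aware of earlier results on invasion from random data in the presence of pinning.

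Our answer involves the two numbers
\begin{equation}
\label{eq:thresholds}
\rmax=\sup_{e\in S^1}\rho_*(e),\qquad \ri=\sup\{\rho_*(e): e\text{ is irrational}\}.
\end{equation}
The first decides whether localized data can invade. We show that the second decides whether sparse random data invade. In the window $\ri<\rho<\rmax$, finitely many rational directions are pinned. They cannot prevent the invasion, but they delay it for an exponentially long time, and they fix the exponent. For \eqref{eq:cubic} with large $\kappa$, the lattice axes are the only pinned directions in nearly all of this window. There the axes govern the time scale, while the outcome is governed by the irrational directions.

\subsection*{Bootstrap Percolation}

The model for these statements comes from probability theory. In two-neighbour bootstrap percolation, a site of $\Z^2$ becomes permanently infected once two of its neighbours are infected. Every positive density $p$ infects the plane \cite{vE}, and the logarithm of the relevant length scale is of order $1/p$ \cite{AL,Hol}. Bollob\'as, Smith and Uzzell \cite{BSU} and Balister, Bollob\'as, Przykucki and Smith \cite{BBPS} showed that all local monotone two-state rules of this type fall into three classes, determined by their stable half-planes. Bollob\'as, Duminil-Copin, Morris and Smith \cite{BDMS} found the exponent in the intermediate class.

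Our theorems establish this classification for the differential equation \eqref{eq:lde}. They do not follow from the results just cited, and our proofs do not use those results. The states of \eqref{eq:lde} are continuous, fronts have infinite tails and seeds can die. In addition, nothing prevents a pinned front from having several stable positions per lattice row. A step on such a front may be stuck when it is alone, yet move when another step pushes it. Nevertheless, we borrow several ideas from this literature, which we indicate below.

\paragraph{Trading detuning for errors}
A small change in $\rho$ absorbs small errors in a differential inequality. This allows us to cut off tails and to round profiles to finitely many values. We show that the supersolution property of a rounded front is encoded by a finite directed graph, and that it depends on $e$ only through the signs of finitely many numbers $y\cdot e$ with $y\in\Z^2$. A front that is pinned in an irrational direction can therefore be bent around the seeds. This is related to the continuity of the Peierls barrier and the depinning force at irrational rotation numbers \cite{Mather,MR,QW}. We count the obstructions to such a bending in the spirit of Lipschitz percolation \cite{DDGHS}.

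\paragraph{Steps on rational fronts}
Suppose that a sufficiently tall step on a pinned rational front fails to sweep along it. We then extract a stationary step of exactly one row. Copies of this step can be joined into a staircase of irrational slope, which is impossible if $\rho>\ri$. Related stationary steps appear in \cite{HMP} and, as discommensurations, in \cite{BMQZ}. It follows that a large droplet grows whenever each of its flat sides meets a suitable group of seeds, as in \cite{vE,AL}.

\paragraph{The exponent}
The integer $\alpha$ is the least number of seeds that no pinned front can absorb. It is modelled on the notion of difficulty in \cite{BDMS}. For the lower bound on the invasion time we adapt the covering arguments of \cite{AL,BSU,BDMS} to supersolutions. For the upper bound we show that a bounded number of groups of $\alpha$ seeds suffices to build a tall step.

\subsection*{Overview}

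We state our results in \S\ref{sec:mr}. In \S\ref{sec:walls} we construct supersolutions from pinned fronts, and in \S\ref{sec:block} we use them to block or delay the invasion. Section \ref{sec:fin} introduces a finite-state model and studies steps on rational fronts. The main theorems are proved in \S\ref{sec:proof}, and the cubic nonlinearity is treated in \S\ref{sec:cubic}. We close in \S\ref{sec:dis} with the questions that remain open.

\section{Main Results}
\label{sec:mr}

We write $x=(i,j)$ and $\cN=\{(\pm1,0),(0,\pm1)\}$. A configuration is a map $u:\Z^2\to[0,1]$. The LDE \eqref{eq:lde} takes the form $\dot u=F_\rho(u)$, with
\begin{equation}
F_\rho(u)_x=\Delta u_x+g(u_x;\rho),\qquad \Delta u_x=\sum_{y\in\cN}(u_{x+y}-u_x).
\end{equation}
We denote its semiflow by $S^\rho_t$ and the origin by $\org$. The following condition is assumed throughout the paper.
\begin{itemize}
\item[(Hg)] For each $\rho\in(0,\bar\rho)$, the function $g=g(\cdot;\rho)$ belongs to $C^1([0,1])$ and satisfies
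\[
g(0)=g(1)=0,\qquad g'(0)<0,\qquad g'(1)<0,\qquad \int_0^1 g(v)\,dv>0 .
\]
There is $a=a(\rho)\in(0,1)$ such that $g<0$ on $(0,a)$ and $g>0$ on $(a,1)$. For each $v\in(0,1)$, the map $\rho\mapsto g(v;\rho)$ is strictly increasing.
\end{itemize}
Note that $a(\rho)$ is strictly decreasing. The coupling strength is absorbed into $g$.

A direction $e\in S^1$ is \emph{rational} if it is perpendicular to a nonzero vector in $\Z^2$. We say that $e$ is \emph{pinned} at $\rho$ if there is a nonincreasing function $\Phi$ with $\Phi(-\infty)=1$ and $\Phi(+\infty)=0$ for which
\begin{equation}
\label{eq:front}
\sum_{y\in\cN}\big(\Phi(\xi+y\cdot e)-\Phi(\xi)\big)+g(\Phi(\xi);\rho)=0,\qquad \xi\in\R .
\end{equation}
This is the travelling wave equation with speed zero. We write $\rho_*(e)$ for the supremum of all $\rho$ at which $e$ is pinned, with $\sup\emptyset=0$, and we define $\rmax$ and $\ri$ by \eqref{eq:thresholds}.

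\begin{prop}
\label{prp:dirs}
Each direction $e$ is pinned for all $\rho<\rho_*(e)$. If $\rho>\ri$, then only finitely many directions are pinned and they are all rational. If $\rho<\ri$, then an open arc of directions is pinned. In particular, $\ri$ is the essential supremum of $\rho_*$.
\end{prop}

Our first theorem states that $\ri$ decides the fate of random data.

\begin{thm}
\label{thm:fate}
Let the initial values $u_x(0)\in[0,1]$ be independent and identically distributed.
\begin{itemize}
\item[(i)] Suppose that $\rho>\ri$ and $\Prob(u_\org(0)>a)>0$. Then almost surely $u_x(t)\to1$ as $t\to\infty$ for every $x\in\Z^2$.
\item[(ii)] Suppose that $\rho<\ri$. For every $\beta\in[0,a)$ and $\eta>0$ there is a constant $C$, independent of the initial law, such that
\[
\Prob\Big(\limsup_{t\to\infty}u_\org(t)\le\eta\Big)\ge 1-C\,\Prob(u_\org(0)>\beta).
\]
\end{itemize}
\end{thm}

To describe the time scale we need two more notions. A configuration $U$ is a \emph{supersolution} at $\rho$ if $F_\rho(U)\le0$. A \emph{wall} in the direction $e$ is a supersolution $\sigma$ for which
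\begin{equation}
\sigma=1\ \text{ on }\{x\cdot e\le-W\},\qquad \sigma=s\ \text{ on }\{x\cdot e\ge W\},
\end{equation}
for some $W>0$ and $s\in(0,a)$. The wall is \emph{flat} if it is a nonincreasing function of $x\cdot e$. A flat wall $\sigma$ \emph{absorbs} a finite set $X\subset\Z^2$ if there is a supersolution $U\ge\sigma$ that differs from $\sigma$ at only finitely many sites and satisfies $S^\rho_t\one_X\le U$ for some $t\ge0$. In other words, whatever survives of the seeds $X$ raises only a finite bump on the wall. We define
\begin{equation}
\alpha(\rho)=\inf\{m\ge0:\ \text{no flat wall in a rational direction absorbs every set of $m$ sites}\}.
\end{equation}
By the comparison principle, $\alpha$ is nonincreasing. We write $\alpha(\rho\pm)$ for its one-sided limits.

Now let $Z\subset\Z^2$ contain each site independently with probability $p$, and take $u(0)=\one_Z$. We record the first and last times at which the origin crosses the unstable zero of $g$,
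\begin{equation}
\tau^-=\inf\{t\ge0:u_\org(t)\ge a\},\qquad \tau^+=\sup\{t\ge0:u_\org(t)\le a\}.
\end{equation}
An event holds \emph{with high probability} if its probability tends to one as $p\to0$.

\begin{thm}
\label{thm:time}
The function $\alpha$ takes values in $\{1,2,\dots\}$ on $(\ri,\rmax)$. In addition, the following statements hold, with positive constants $c$ and $C$ that do not depend on $p$.
\begin{itemize}
\item[(i)] If $\rho>\rmax$, then $p^{-1/4}\le\tau^-\le\tau^+\le p^{-C}$ with high probability.
\item[(ii)] If $\ri<\rho<\rmax$, then with high probability
\[
c\,p^{-\alpha(\rho+)}\le\log\tau^-\le\log\tau^+\le C\,p^{-\alpha(\rho-)} .
\]
In particular, $\log\tau^\pm$ is of order $p^{-\alpha(\rho)}$ for all $\rho$ outside a discrete subset of $(\ri,\rmax)$.
\item[(iii)] If $\rho<\ri$, then $\Prob(\tau^-=\infty)\ge1-Cp$.
\end{itemize}
\end{thm}

Our final result shows that all three regimes occur for the cubic nonlinearity.

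\begin{thm}
\label{thm:cubic}
Consider \eqref{eq:cubic}, so that $a=\frac12-\rho$. Fix $\delta\in(0,1)$. For all sufficiently large $\kappa$ the following statements hold.
\begin{itemize}
\item[(i)] If $\kappa a^2\le4-\delta$, then no direction is pinned.
\item[(ii)] If $4\le\kappa a^2\le8-\delta$, then exactly the four axis directions are pinned and $\alpha=1$.
\item[(iii)] If $\kappa a^2\ge8$, then every direction is pinned.
\end{itemize}
In particular, $0<\ri<\rmax<\frac12$, and $\log\tau^\pm$ is of order $1/p$ when $4<\kappa a^2<8-\delta$.
\end{thm}

\section{Walls}
\label{sec:walls}

We write $B_R=\{x\in\Z^2:|x|\le R\}$ and $K(\rho)=\max|g'(\cdot;\rho)|$, and we use $\wedge$ and $\vee$ for minima and maxima. A configuration $w$ is a \emph{subsolution} if $F_\rho(w)\ge0$. We freely use the following consequences of the comparison principle.

The map $S^\rho_t$ preserves order and is nondecreasing in $\rho$. A solution that starts below a supersolution stays below it. A solution that starts at a subsolution increases to an equilibrium. Infima of supersolutions are supersolutions, and suprema of subsolutions are subsolutions. All these notions respect the symmetries of $\Z^2$. Finally, Gronwall's inequality with the weight $\exp(-|\cdot-x|)$ gives a constant $C_g=C_g(\rho)$ for which
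\begin{equation}
\label{eq:speed}
u=v\ \text{ on }x+B_R\quad\Longrightarrow\quad |(S^\rho_tu)_x-(S^\rho_tv)_x|\le\exp(C_gt-R).
\end{equation}

Our first lemma converts a change in $\rho$ into a tolerance for errors.

\begin{lem}
\label{lem:margin}
For any $\rho<\rho'$ there are $c_0,\eta_0\in(0,1)$ such that the following statements hold for all $0<\eta\le\eta_0$.
\begin{itemize}
\item[(i)] If $F_{\rho'}(V)\le c_0\eta$, then $(V+\eta)\wedge1$ is a supersolution at $\rho$.
\item[(ii)] If $F_\rho(V)\ge-c_0\eta$, then $(V-\eta)\vee0$ is a subsolution at $\rho'$.
\item[(iii)] If the configurations $V(t)$ satisfy $\dot V\ge F_{\rho'}(V)-c_0\eta$, then $S^\rho_tV(0)\le V(t)+\eta$ for all $t\ge0$.
\end{itemize}
\end{lem}
\begin{proof}
Pick $c_0$ and $\delta$ so that $g'(\cdot;\rho)\le-c_0$ on $[0,2\delta]\cup[1-2\delta,1]$. On $[\delta,1-\delta]$, the difference $g(\cdot;\rho')-g(\cdot;\rho)$ has a positive minimum. Together these facts give
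\begin{equation}
\label{eq:margin}
g(v+\eta;\rho)\le g(v;\rho')-c_0\eta,\qquad 0\le v\le1-\eta,
\end{equation}
for all small $\eta$. At a site with $V_x+\eta<1$ we hence have $F_\rho((V+\eta)\wedge1)_x\le F_{\rho'}(V)_x-c_0\eta$. At a site where a configuration equals $1$, the value of $F_\rho$ is nonpositive. This proves (i) and, by comparison, (iii). Item (ii) follows in the same way by applying \eqref{eq:margin} with $v=V_x-\eta$.
\end{proof}

The next result uses a classical variational argument; compare \cite{BL}. It involves the energy
\begin{equation}
\label{eq:energy}
E(u)=\frac12\sum_{\text{edges }xy}(u_x-u_y)^2-\sum_xG(u_x),\qquad G(v)=\int_0^vg(v';\rho)\,dv',
\end{equation}
which satisfies $\partial E/\partial u_x=-F_\rho(u)_x$.

\begin{lem}
\label{lem:nucleus}
For any $\rho$, $R$ and $\theta>0$, there is a finitely supported subsolution $w$ with $w<1$ everywhere and $w\ge1-\theta$ on $B_R$.
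\end{lem}
\begin{proof}
Let $w$ minimize $E$ among the configurations that vanish outside an $N\times N$ square $Q$. If $w_x>0$, then $w_x$ can be lowered, so $F_\rho(w)_x\ge0$. If $w_x=0$, this inequality is automatic. A subsolution that equals $1$ at a site also equals $1$ at its neighbours, so we have $w<1$.

The bound $E(w)\le E(\one_Q)$ gives $\sum_{x\in Q}(G(1)-G(w_x))\le2N$. By (Hg) we have $G(v)<G(1)$ for $v<1$. Hence only $O(N)$ sites of $Q$ have $w_x<1-\theta$. For large $N$, some translate of $B_R$ inside $Q$ avoids these sites. It remains to translate $w$.
\end{proof}

\begin{lem}
\label{lem:wall}
If there is a wall in the direction $e$ at $\rho$, then $e$ is pinned at $\rho$. If $e$ is pinned at $\rho'$, then there is a flat wall in the direction $e$ at every $\rho<\rho'$.
\end{lem}
\begin{proof}
Let $\sigma$ be a wall and take $w$ from Lemma \ref{lem:nucleus} with $w_\org>a$. For $\xi\in\R$ consider the subsolution
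\[
w^\xi=\sup\{w(\cdot-z):z\in\Z^2,\ z\cdot e\le-\xi\}
\]
and write $\Phi(\xi)=\lim_{t\to\infty}(S^\rho_tw^\xi)_\org$. By translation invariance, the equilibrium $\lim_tS^\rho_tw^\xi$ equals $\Phi(\xi+x\cdot e)$ at the site $x$. Thus $\Phi$ solves \eqref{eq:front}. It is nonincreasing, so its limits at $\pm\infty$ are zeros of $g$. We have $\Phi(0)\ge w_\org>a$, which gives $\Phi(-\infty)=1$. For large $\xi$ we have $w^\xi\le\sigma$, so $\Phi(+\infty)\le s<a$ and hence $\Phi(+\infty)=0$.

Conversely, let $\Phi$ solve \eqref{eq:front} at $\rho'$. Let $V$ be obtained from $\Phi(x\cdot e)$ by replacing all values below $\theta$ by zero. Then $F_{\rho'}(V)\le(4+K(\rho'))\theta$. For small $\eta$ and smaller $\theta$, Lemma \ref{lem:margin} shows that $(V+\eta)\wedge1$ is a flat wall at $\rho$.
\end{proof}

A flat wall in the direction $e$ with tail value $s$ can be used to enclose squares. Write $\|x\|=|x\cdot e|\vee|x\cdot e^\perp|$, and let $D$ be a closed ball for this norm, which we call a \emph{square}. Rotate the wall through multiples of $\pi/2$, translate the four copies to the sides of $D$ and take their minimum. This yields a supersolution $\sigma^D\ge s$ with
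\begin{equation}
\label{eq:square}
\sigma^D=1\ \text{ on }D,\qquad \sigma^D=s\ \text{ at $\|\cdot\|$-distance at least $W_1$ from }D,
\end{equation}
where $W_1$ does not depend on $D$. In particular, finitely supported data never invade if $\rho<\rmax$.

We now show that pinned fronts can be bent.

\begin{lem}
\label{lem:flex}
Pick $\rho<\rho'$ and $0<\eta\le\eta_0$. There is an integer $n$ with the following property. Suppose that $e$ is pinned at $\rho'$ and that the set $A\subset\Z^2$ satisfies
\begin{equation}
\label{eq:cone}
A+y\subset A\qquad\text{for all }y\in B_n\text{ with }y\cdot e\le0 .
\end{equation}
Then there is a supersolution $U\ge\eta$ at $\rho$ with $U=1$ on $A$ and $U=\eta$ outside $A+B_n$.
\end{lem}
\begin{proof}
Choose $n\ge2$ so that $\eps=1/n$ satisfies $(4+K(\rho'))\eps\le c_0\eta$. Let $\Phi$ solve \eqref{eq:front} at $\rho'$. For $1\le j\le n-1$, the set $I_j=\{\Phi\ge j\eps\}$ is a left half-line with a finite endpoint. We also write $I_0=\R$.

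Form a directed graph on $\{1,\dots,n-1\}$ by drawing an arrow $j\to i$ with label $y\in\cN\cup\{\org\}$ whenever $I_j+y\cdot e\subset I_i$. Comparing endpoints, we see that the labels along a simple cycle add up to a vector $y\in B_n$ with $y\cdot e\le0$.

Let $A_i$ be the union of the sets $A+y$, where $y$ runs over the label sums of all directed paths that end at $i$, including the empty path. Any path can be made self-avoiding by deleting simple cycles. In view of \eqref{eq:cone}, this gives $A\subset A_i\subset A+B_n$. By construction, an arrow $j\to i$ with label $y$ implies $A_j+y\subset A_i$. Taking $y=\org$ shows that $A_1\supset\dots\supset A_{n-1}$.

We write $V=\eps\sum_i\one_{A_i}$ and claim that $F_{\rho'}(V)\le c_0\eta$. If $V_x=1-\eps$, then $\Delta V_x\le0$ and $g(V_x;\rho')\le K(\rho')\eps$, as desired. Otherwise we have $V_x=(i-1)\eps$ and $x\notin A_i$ for some $i\le n-1$. For $y\in\cN\cup\{\org\}$, write $V_{x-y}=j(y)\eps$. If $j(y)\ge1$, then $x-y\in A_{j(y)}$, so there is no arrow $j(y)\to i$ with label $y$. In all cases, there hence exists $\xi_y\notin I_i$ with $\xi_y-y\cdot e\in I_{j(y)}$. The smallest of these five numbers, say $\xi$, satisfies
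\[
\Phi(\xi)<V_x+\eps,\qquad \Phi(\xi-y\cdot e)\ge V_{x-y}\quad\text{for all }y\in\cN\cup\{\org\}.
\]
Evaluating \eqref{eq:front} at $\xi$ now gives $F_{\rho'}(V)_x\le(4+K(\rho'))\eps$, which proves the claim. By Lemma \ref{lem:margin} we can take $U=(V+\eta)\wedge1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:dirs}]
The first statement follows from Lemma \ref{lem:wall}. Pick $\rho<\rho'$ and a small $\eta$, and take $n$ from Lemma \ref{lem:flex}. Suppose that $e$ is pinned at $\rho'$ and is not perpendicular to any nonzero vector in $B_n$. For all $e'$ near $e$, the half-plane $A=\{x\cdot e'\le0\}$ satisfies \eqref{eq:cone}. The resulting supersolution is a wall in the direction $e'$. Hence an open arc is pinned at $\rho$, and $\rho\le\ri$.

If $\rho<\ri$, we apply this with an irrational $e$ that is pinned at some $\rho'>\rho$. If $\rho'>\ri$, we pick $\rho\in(\ri,\rho')$ and conclude that every direction pinned at $\rho'$ is perpendicular to a nonzero vector in $B_n$.
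\end{proof}

\section{Blocking and Delay}
\label{sec:block}

In this section we obtain all the upper bounds for $u$ that we need. We first show that an irrational pinned direction blocks sparse seeds forever.

\begin{prop}
\label{prp:sub}
Item (ii) of Theorem \ref{thm:fate} and item (iii) of Theorem \ref{thm:time} hold.
\end{prop}
\begin{proof}
Pick $\rho'>\rho$ and an irrational $e$ that is pinned at $\rho'$. Then $-e$ is pinned as well. We may assume that $\eta\le\eta_0$ and $\eta<a$, and we take $n$ from Lemma \ref{lem:flex}.

Write $Z=\{x:u_x(0)>\beta\}$ and $p=\Prob(\org\in Z)$. The solution to $\dot v=g(v;\rho)$ with $v(0)=\beta$ tends to zero. By \eqref{eq:speed}, there are hence $T$ and $R$ such that $u(T)\le\eta$ outside $Z+B_R$. If $\beta=0$ we can take $T=R=0$.

Let $\cC$ be the set of all finite sums of vectors $y\in B_n$ with $y\cdot e\le0$. Since $e$ is irrational, there is $\mu>0$ such that $y\cdot e\le-\mu|y|$ for all $y\in\cC$. Upon writing $\Gamma=\cC+B_{2(R+n+1)}$, we see that
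\[
M=\sum_{y\in\Gamma}\exp(y\cdot e)<\infty .
\]
A \emph{loop} is a sequence $\org,z_1,\dots,z_j,\org$ with $j\ge1$, in which the $z_i$ are distinct points of $Z$ and all increments lie in $\Gamma$. The increments of a loop add up to zero, so the product of their weights $\exp(y\cdot e)$ equals one. The expected number of loops is therefore at most $\sum_{j\ge1}p^jM^{j+1}$. It follows that a loop exists with probability at most $2M^2p$.

Suppose that there is no loop. Let $Z^-$ be the set of seeds that can be reached from $\org$ by a chain of seeds with increments in $\Gamma$. Write $Z^+=Z\setminus Z^-$ and
\[
A^-=Z^-+\cC+B_R,\qquad A^+=Z^+-\cC+B_R .
\]
The sets $A^\pm+B_{n+1}$ are disjoint, since otherwise $z^+-z^-\in\Gamma$ for some $z^\pm\in Z^\pm$. Neither set contains $\org$. Indeed, $\org\in A^-+B_{n+1}$ would produce a loop, while $\org\in A^++B_{n+1}$ would make a point of $Z^+$ reachable in one step.

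Apply Lemma \ref{lem:flex} to $(e,A^-)$ and $(-e,A^+)$ to obtain supersolutions $U^-$ and $U^+$. At any given site and its neighbours, at least one of them equals the minimal value $\eta$. Hence $U=U^-\vee U^+$ is a supersolution. We have $u(T)\le U$ and $U_\org=\eta$, so $u_\org(t)\le\eta$ for all $t\ge T$.
\end{proof}

We next show that a wall that absorbs all small sets delays the invasion.

\begin{prop}
\label{prp:lower}
Let $\rho<\rho'$ and $m\ge0$. Suppose that at $\rho'$ some flat wall in a rational direction absorbs every set of $m$ sites. Then there is $c>0$ such that the solution at $\rho$ with $u(0)=\one_Z$ satisfies $\log\tau^-\ge c\,p^{-(m+1)}$ with high probability.
\end{prop}
\begin{proof}
Let $s<a(\rho')$ be the tail value of the wall, and pick $\eta$ with $2\eta\le\eta_0$ and $s+3\eta<a(\rho)$. By comparison, the wall also absorbs all sets with fewer than $m$ sites. In Steps 1 and 4, supersolutions are taken at $\rho'$ unless stated otherwise.

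\emph{Step 1: a single cluster.} For each set $X$ with $1\le|X|\le m$, fix a square $D_X\supset X$, so that $S^{\rho'}_t\one_X\le\sigma^{D_X}$ for all $t$. We claim that there are $R(X)$ and $t(X)$, unchanged by translations of $X$, with the following properties.
\begin{itemize}
\item[(a)] Outside $X+B_{R(X)-1}$ we have $\sigma^{D_X}=s$ and $S^{\rho'}_t\one_X\le c_0\eta/4$ for all $t\ge0$.
\item[(b)] For each rotated and translated copy $\sigma'$ of the wall, there is a supersolution $U\ge\sigma'$ that equals $\sigma'$ outside $X+B_{R(X)}$ and satisfies $S^{\rho'}_t\one_X\le U$ for $t\ge t(X)$.
\end{itemize}
To see (a), note that $g(v;\rho')\le-\nu v$ on $[0,s]$ for some $\nu>0$. Outside a finite set, the solution hence satisfies $\dot v\le\Delta v-\nu v$. It therefore stays below $C\exp(-\mu|x|)$ for suitable $C$ and $\mu>0$.

For (b), write $Y=\{\sigma^{D_X}\ne s\}$. If $\sigma'=1$ on $Y$, take $U=\sigma'$. If $\sigma'=s$ on $Y+B_2$, take $U=\sigma'\vee\sigma^{D_X}$. Since the direction is rational, only finitely many copies $\sigma'$ remain, and for these we use absorption.

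We call $X+B_{R(X)+2}$ the \emph{zone} of $X$.

\emph{Step 2: light and heavy seeds.} Write $d_1=0$ and $d_{j+1}=2d_j+2\varrho_j$ for $1\le j\le m$. Here $\varrho_j$ is the maximum of $R(X)+2$ over all sets with at most $j$ sites and diameter at most $d_j$. For a scale $L$ to be chosen below, let $Z'=Z\cap B_L$. A point of $Z'$ is \emph{heavy} if it lies in a subset of $Z'$ with $m+1$ points and diameter at most $d_{m+1}$. Otherwise it is \emph{light}.

Start with each light seed as a separate cluster, and repeatedly merge two clusters whose zones meet. By induction, a cluster with $j$ points has diameter at most $d_{j\wedge(m+1)}$. A cluster with more than $m$ points would consist of heavy seeds, so it never appears. We end up with clusters of at most $m$ points with disjoint zones. Only finitely many shapes are possible. Let $T$ be an upper bound for their times $t(X)$, and let $R_1$ be an upper bound for the diameters of their zones.

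Pick $R_2$ with $\exp(C_gT-R_2)\le\eta$ and an integer $R_3\ge R_1+R_2+2W_1+4$. Put a square of radius $R_3$ around each heavy seed. If two squares with radii $r_1$ and $r_2$ are at $\|\cdot\|$-distance at most $R_3$, replace them by one square that contains both. We can give it a lattice centre and an integer radius of at most $r_1+r_2+R_3$. Continue until no such pair remains. The quantity $r+R_3$ is subadditive in this process, so each square of radius $r$ that appears contains at least $r/(2R_3)$ heavy seeds.

\emph{Step 3: the squares are small.} If a square of radius $r$ appears, then it meets at least $N=\lceil c_1r\rceil$ disjoint subsets of $Z$ with $m+1$ points and diameter at most $d_{m+1}$. Here $c_1>0$ is a constant, and the subsets are selected greedily. There are $O(r^2)$ candidates for each subset. For a given square, the probability of this event is hence at most
\begin{equation}
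\label{eq:crowded}
\frac{(Cr^2p^{m+1})^N}{N!}\le(C_1rp^{m+1})^N .
\end{equation}
Write $r_*=(9C_1)^{-1}p^{-(m+1)}$ and $L=\exp(c_1r_*/3)$. For $r\le3r_*$, the bound \eqref{eq:crowded} is at most $\exp(-c_1r)$.

The largest radius at most triples in each merge. If any radius exceeds $r_*$, then some square with $r\in[r_*,3r_*]$ appears. This has probability $O(L^2r_*\exp(-c_1r_*))$, which tends to zero. The probability that a square of radius at most $r_*$ comes within $\|\cdot\|$-distance $W_1$ of $\org$ is bounded by
\[
\sum_{R_3\le r\le r_*}Cr^2(C_1rp^{m+1})^{\lceil c_1r\rceil},
\]
which tends to zero by dominated convergence. With high probability, $\org$ is therefore at $\|\cdot\|$-distance more than $W_1$ from all squares, and at distance more than $R_1+R_2$ from all seeds. We work on this event.

\emph{Step 4: the supersolution.} Let $\sigma^*$ be the maximum of $s$ and the functions $\sigma^D$ for all final squares $D$. The squares are well separated, so $\sigma^*$ is a supersolution. Each zone meets at most one of the sets $\{\sigma^D\ne s\}$.

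Consider a cluster $X$. If its zone meets $\{\sigma^D\ne s\}$, let $U^X$ be the minimum of the four supersolutions that (b) provides for the four walls of $\sigma^D$. If it meets no such set, let $U^X=\sigma^{D_X}$. In both cases $U^X\ge\sigma^*$ on the zone, with equality on the part outside $X+B_{R(X)}$. Replacing $\sigma^*$ by $U^X$ on each zone hence gives a supersolution $U$. It equals $1$ on the squares and satisfies $U_\org=s$.

Now write
\[
V(t)=\sum_X\one_{X+B_{R(X)}}\,S^{\rho'}_t\one_X ,
\]
with the sum taken over the clusters. By (a) and the disjointness of the zones, we have $\dot V\ge F_{\rho'}(V)-c_0\eta$. By construction, $V(T)\le U$. Lemma \ref{lem:margin}(iii) shows that the solution at $\rho$ generated by the light seeds lies below $U+\eta$ at time $T$.

By \eqref{eq:speed}, adding the heavy seeds changes this solution by at most $\eta$ outside the squares. Hence $S^\rho_T\one_{Z'}\le(U+2\eta)\wedge1$, and the right-hand side is a supersolution at $\rho$. This gives $(S^\rho_t\one_{Z'})_\org\le s+2\eta$ for $t\ge T$. For $t\le T$ the same bound follows from \eqref{eq:speed}. A final application of \eqref{eq:speed} yields $u_\org(t)\le s+3\eta<a(\rho)$ for all $t\le L/(2C_g)$, provided that $p$ is small.
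\end{proof}

\section{A Finite-State Model}
\label{sec:fin}

Throughout this section we fix $\ri<\rho_-<\rho$ and take $c_0$ and $\eta_0$ from Lemma \ref{lem:margin} for this pair. We introduce a finite-state version of the inequality $F\le0$ that lies between these two parameter values.

Write $K'=K(\rho)+5$ and $a=a(\rho)$. Pick $\eta>0$ so small that $\eta'=K'\eta/c_0$ satisfies $\eta'\le\eta_0$ and $\eta'<a$, and that $b=a+\eta$ satisfies $b<1-\eta$. Then pick an integer $n$ so large that $\eps=(1-\eta)/n$ satisfies
\[
K'\eps\le\eta,\qquad K'\eps<g(\cdot;\rho)\ \text{ on }[b,1-\eta].
\]
The states are $\Sigma=\{0,\eps,\dots,n\eps\}$, and we denote the top state by $\top=1-\eta$. We define
\begin{equation}
\gamma(v)=\begin{cases}\big(g(v;\rho)\wedge0\big)-K'\eps,& v\le b,\\ g(v;\rho)-K'\eps,& v>b .\end{cases}
\end{equation}
Note that $\gamma\le-5\eps$ on $[0,b]$, while $\gamma>0$ on $(b,\top]$.

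A map $U:\Z^2\to\Sigma$ is \emph{stable} at $x$ if $U_x=\top$ or $\Delta U_x+\gamma(U_x)\le0$. It is a \emph{barrier} on a set if it is stable at all sites of that set. If no set is mentioned, we mean $\Z^2$.

Stability at $x$ is preserved when the neighbours of $x$ are lowered. Infima and pointwise limits of barriers are therefore barriers, as are the constants $0$ and $\top$. In particular, every $V:\Z^2\to\Sigma$ has a \emph{closure} $[V]$, the smallest barrier above $V$. The closure preserves order and commutes with the symmetries of $\Z^2$.

\subsection{Relation to the LDE}

The \emph{projection} of a configuration $u$ is $\pi(u)=\eps\lfloor u/\eps\rfloor\wedge\top$. The \emph{lift} $\overline U$ of a map $U:\Z^2\to\Sigma$ equals $1$ where $U=\top$ and equals $(U+\eta')\wedge1$ elsewhere.

\begin{lem}
\label{lem:transfer}
If $F_\rho(u)_x\le\eps$, then $\pi(u)$ is stable at $x$. If $U$ is a barrier, then $\overline U$ is a supersolution at $\rho_-$.
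\end{lem}
\begin{proof}
Write $U=\pi(u)$ and suppose that $U_x<\top$. Then $u_x-\eps<U_x\le u_x$, which gives $\Delta U_x\le\Delta u_x+4\eps$ and $\gamma(U_x)\le g(u_x;\rho)-5\eps$. This proves the first claim.

For the second claim, let $V$ be obtained from $U$ by replacing $\top$ by $1$. We have $g(v;\rho)\le\gamma(v)+K'\eps+K(\rho)\eta$ for all $v\in\Sigma$. Hence $F_\rho(V)\le4\eta+K'\eps+K(\rho)\eta\le c_0\eta'$, and Lemma \ref{lem:margin}(i) applies.
\end{proof}

We say that $V$ is \emph{tame} at $x$ if either $V_x\notin(0,b]$ or some neighbour of $x$ has a larger value than $x$. Tameness at all sites is preserved by suprema and by pointwise limits.

\begin{lem}
\label{lem:tame}
If $V$ is tame at $x$, then so is $[V]$. In addition, suppose that $U$ is a tame barrier and a nonincreasing function of $x\cdot e$. If $U<\top$ at some site with $x\cdot e\le H$, then $U=0$ on $\{x\cdot e>H+2n\}$.
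\end{lem}
\begin{proof}
Suppose that $[V]$ is not tame at $x$. Since $V$ is tame at $x$ and $V\le[V]$, we must have $[V]_x>V_x$. Lower $[V]_x$ by $\eps$. The discrete Laplacian at $x$ is then at most $4\eps$, while $\gamma\le-5\eps$. We hence obtain a smaller barrier above $V$, which is impossible.

Turning to $U$, note that $\Delta U_x<0$ whenever $b<U_x<\top$, so such a site has a smaller neighbour. Following smaller neighbours for at most $n$ steps, we find that $U\le b$ on $\{x\cdot e\ge H+n\}$. By tameness, each site with $U_x>0$ lies within distance $n$ of a site where $U>b$. The claim follows.
\end{proof}

A \emph{discrete wall} in the direction $e$ is a tame barrier that is a nonincreasing function of $x\cdot e$, equals $\top$ for all sufficiently negative $x\cdot e$ and vanishes for all sufficiently large $x\cdot e$. Let $\cP$ be the set of directions that have a discrete wall. The lift of a discrete wall is a flat wall at $\rho_-$. By Lemma \ref{lem:wall} and Proposition \ref{prp:dirs}, the set $\cP$ is therefore finite and consists of rational directions. It is invariant under rotation by $\pi/2$, and it is empty if $\rho_->\rmax$.

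The closure of $\top\one_{\{x\cdot e\le0\}}$ is a nonincreasing function of $x\cdot e$, by translation invariance. By Lemma \ref{lem:tame}, it is either a discrete wall or identically $\top$. This yields a local growth rule away from $\cP$.

\begin{lem}
\label{lem:free}
For each compact set $\mathcal K\subset S^1\setminus\cP$ there is $R$ with the following property. If $\nu\in\mathcal K$, and if $U$ is a barrier on $B_R$ that equals $\top$ on $B_R\cap\{x\cdot\nu\le-2\}$, then $U_\org=\top$.
\end{lem}
\begin{proof}
Otherwise, take counterexamples with $R\to\infty$ and pass to a convergent subsequence. This gives $\nu\in\mathcal K$ and a barrier that equals $\top$ on $\{x\cdot\nu<-2\}$ but not at $\org$. Hence $\nu\in\cP$, a contradiction.
\end{proof}

\subsection{Steps on rational walls}

Fix $e\in\cP$ and either of the two unit vectors $e^\perp$. We use the coordinates $l=x\cdot e^\perp$ and $h=x\cdot e$, and we write $I\times J$ for the set of sites with $l\in I$ and $h\in J$. Let $k=|k|e^\perp$ be the primitive lattice vector in the direction $e^\perp$. The values of $h$ form the set $\lambda\Z$ with $\lambda=1/|k|\le1$, and each row $\{h=\text{const}\}$ is one orbit of the translation by $k$. A map is \emph{flat} on a region if it depends only on $h$ there. We say that $U$ \emph{dominates} $V$ over an interval $I$ if $U\ge V$ on $I\times[-1,\infty)$.

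The sets $[j|k|,j|k|+2]\times\R$ with $j\in\Z$ are called \emph{windows}. Neighbouring sites differ by at most one in each coordinate. Two barriers that agree on a window can therefore be pasted together along it, one on each side, to form a new barrier.

Our first result says that closures can be computed from a finite piece of the wall, with a margin that does not depend on the length of this piece.

\begin{lem}
\label{lem:strip}
For each $H\ge0$ there is $C\ge H$ with the following property. Let $l_1\le l_2$ and write $I=[l_1-C,l_2+C]$. Suppose that $V$ equals $\top$ on $\{h\le0\}$, vanishes on $\{h>H\}$ and is flat on each of the regions $\{l<l_1\}$ and $\{l>l_2\}$. If $U$ is a barrier on $I\times[0,C]$ that dominates $V$ over $I$, then $U$ dominates $[V]$ over $[l_1,l_2]$.
\end{lem}
\begin{proof}
Choose a discrete wall $\sigma$ that equals $\top$ on $\{h\le H\}$. It vanishes on $\{h>H'\}$ for some $H'$, and we take $C\ge H'+2$. Define $U'=\top$ on $\{h\le0\}$ and $U'=U\wedge\sigma$ on $\{h>0\}$. Then $U'\ge V$ on $I\times\R$, and $U'$ is stable at all sites with $l\in[l_1-C+1,l_2+C-1]$.

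The number of patterns that $U'$ can show on a window is bounded in terms of $H'$. If $C$ is large, two windows inside $(l_2,l_2+C-1]\times\R$ hence carry the same pattern. Redefine $U'$ to the right of the first of these windows, by repeating the part between the two windows periodically. Do the same on the left of $l_1$. The result is a barrier on $\Z^2$. It lies above $V$, because $V$ is flat in the regions that were modified. It hence lies above $[V]$, and it is dominated by $U$ over $[l_1,l_2]$.
\end{proof}

The next result is the point at which the absence of irrational pinned directions drives the growth. It states that a tall step sweeps along a wall of any length.

\begin{lem}
\label{lem:step}
There is $C$ with the following property for every $\ell\ge0$. Suppose that $U$ is a barrier on $[-C,\ell+C]\times[0,C]$ and that $U=\top$ on
\[
\big([-C,\ell+C]\times[-1,0]\big)\cup\big([-C,0]\times[0,C]\big).
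\]
Then $U=\top$ on $[0,\ell]\times[0,4]$.
\end{lem}
\begin{proof}
Write $H=2n+5$. Let $V$ equal $\top$ on $\{h\le0\}\cup\{l\le0,\ h\le H\}$ and $0$ elsewhere, and write $W=[V]$. By Lemma \ref{lem:strip}, it suffices to show that $W=\top$ on $\{h\le4\}$.

The barrier $W$ is tame and lies below a discrete wall. It also inherits from $V$ the property that $W_{x+y}\le W_x$ whenever $l(y)\ge0$ and $h(y)\ge0$. Only finitely many rows contain values other than $0$ and $\top$, and there are finitely many states. Hence there is $l_0>0$ such that $W$ agrees on $\{l\ge l_0\}$ with a flat map $\sigma\le W$. This $\sigma$ is a limit of translates of $W$, so it is a discrete wall.

Suppose that $\sigma<\top$ on some row with $h\le4$. Lemma \ref{lem:tame} gives $\sigma=0$ for $h>2n+4$. The shifted wall $\sigma^+(h)=\sigma(h-\lambda)$ therefore satisfies $\sigma^+\le V$ on $\{l\le0\}$. The barrier $W'=W\wedge\sigma^+$ then satisfies $\sigma\le W'\le\sigma^+$, together with
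\[
W'=\sigma^+\ \text{ on }\{l\le0\},\qquad W'=\sigma\ \text{ on }\{l\ge l_0\}.
\]
In other words, $W'$ is a stationary step of exactly one row.

Pick a real number $M\ge l_0+2|k|+4$. For $j\in\Z$, choose sites $z_j$ with $h(z_j)=-j\lambda$ and $|l(z_j)-jM|\le|k|$. Define
\[
\widehat W_x=W'_{x-z_j}\qquad\text{for } l(z_j)\le l(x)<l(z_{j+1}).
\]
The translates by $z_j$ and $z_{j+1}$ both equal $\sigma(h+j\lambda)$ on the band $l(z_j)+l_0\le l\le l(z_{j+1})$, which has width at least $4$. Hence $\widehat W$ is a barrier. It equals $\top$ where $h+\lambda l/M$ is sufficiently negative, and it vanishes where this quantity is sufficiently large. Its lift is thus a wall at $\rho_-$ in the direction of $e+(\lambda/M)e^\perp$. For all but countably many $M$ this direction is irrational. By Lemma \ref{lem:wall}, this contradicts $\rho_->\ri$.
\end{proof}

\subsection{Building a step from small groups of seeds}

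We continue to work with $e\in\cP$. We first describe what remains of a finite set $X$ of seeds after a long time.

Since there is a flat wall at $\rho_-$, the bound \eqref{eq:square} shows that $S^{\rho_-}_t\one_X<a(\rho_-)$ outside a fixed finite set. This solution stays in $\ell^2(\Z^2)$. Its energy \eqref{eq:energy} is bounded below, because $G\le0$ on $[0,a(\rho_-)]$, and it decreases at the rate $\|F_{\rho_-}\|_{\ell^2}^2$. There is hence a time $t_X$ at which $\omega_X=S^{\rho_-}_{t_X}\one_X$ satisfies $|F_{\rho_-}(\omega_X)|\le c_0\eps$. We use the same time for all translates of $X$, and we write
\begin{equation}
w_X=(\omega_X-\eps)\vee0,\qquad q_X=\pi(w_X).
\end{equation}
By Lemma \ref{lem:margin}(ii), $w_X$ is a finitely supported subsolution at $\rho$. Since also $\eta'\ge2\eps$, we have
\begin{equation}
\label{eq:crumb}
S^\rho_t\one_X\ge w_X\ \text{ for all }t\ge t_X,\qquad\qquad U\ge q_X\ \Longrightarrow\ \overline U\ge\omega_X .
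\end{equation}

\begin{lem}
\label{lem:help}
Suppose that $m=\alpha(\rho_-)$ is finite and pick $H>0$. There are constants $c,C>0$, an integer $N\ge1$ and sets $X_1,\dots,X_M$ of $m$ sites each with the following property. For each $\ell\ge C$, there are intervals $J,J_1,\dots,J_M\subset[0,\ell]$ of length at least $c\ell$ such that the conditions
\begin{itemize}
\item[(a)] $U$ is a barrier on $[0,\ell]\times[0,C]$ and $U=\top$ on $[0,\ell]\times[-1,0]$;
\item[(b)] for each $i$ there is $j\in N\Z$ with $j|k|\in J_i$ and $U\ge q_{X_i+jk}$
\end{itemize}
together imply that $U=\top$ on $J\times[0,H]$.
\end{lem}
\begin{proof}
\emph{Step 1: a periodic wake.} Let $\sigma$ be a discrete wall that equals $\top$ on $\{h\le0\}$. By the definition of $\alpha$, there is a set $X$ of $m$ sites that the flat wall $\overline\sigma$ does not absorb at $\rho_-$. Write $W=[\sigma\vee q_X]$. By Lemma \ref{lem:transfer} and \eqref{eq:crumb}, $\overline W$ is a supersolution above $\overline\sigma$ and $\omega_X$. Hence $W$ differs from $\sigma$ at infinitely many sites. Since $W$ lies below a translate of $\sigma$, these sites lie in finitely many rows. We assume that infinitely many of them have $l>0$; the other case is the mirror image.

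To the right of the support of $q_X$, we can find two windows on which $W$ has the same pattern. Let the first one start at $l_0$, and let the second one be its translate by $Nk$. By pasting, we can delete the part between these windows, or insert a second copy of it. Both operations produce barriers above $\sigma\vee q_X$. The minimality of $W$ hence gives
\[
W\le W(\cdot+Nk)\ \text{ on }\{l\ge l_0\},\qquad W\le W(\cdot-Nk)\ \text{ on }\{l\ge l_0+N|k|\}.
\]
It follows that $W$ agrees on $\{l\ge l_0\}$ with an $Nk$-periodic map $P$. We have $P\ge\sigma$ and $P\ne\sigma$. In addition, $P$ is tame, since Lemma \ref{lem:tame} shows that $W$ is tame outside the support of $q_X$.

Now write
\[
V'=\sup\{P(\cdot-y):y\in\Z^2,\ h(y)\le0\},\qquad\sigma'=[V'].
\]
The map $V'$ is tame, is a nonincreasing function of $h$ and lies below a translate of $\sigma$. Hence $\sigma'$ is a discrete wall with $\sigma'\ge\sigma$ and $\sigma'\neq\sigma$. Since $P$ is periodic, and $P(\cdot-y)\le\sigma$ when $h(y)$ is very negative, we have $V'=\sigma\vee\max_{y\in Y}P(\cdot-y)$ for a finite set $Y\subset\{h\le0\}$.

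\emph{Step 2: from $\sigma$ to $\sigma'$ on a finite piece.} Let $I$ be a long interval with middle third $I^0$ and right third $I^+$. Suppose that $U$ is a barrier on $I\times[0,C]$ for a sufficiently large $C$, and that $U$ dominates $\sigma$ over $I$. Suppose also that for each $y\in Y$ there is $j\in N\Z$ with $j|k|\in I^0$ and $U\ge q_{X+y+jk}$.

Since $h(y)\le0$, we have $\sigma\ge\sigma(\cdot-y-jk)$ and therefore
\[
[\sigma\vee q_{X+y+jk}]\ge W(\cdot-y-jk).
\]
The right-hand side equals $P(\cdot-y)$ for $l\ge l_0+l(y)+j|k|$. By Lemma \ref{lem:strip}, $U$ hence dominates $P(\cdot-y)$ over $I^+$, apart from pieces of bounded length at its two ends. The same is then true for $V'$. A second application of Lemma \ref{lem:strip} shows that $U$ dominates $\sigma'$ over the middle third of $I^+$, provided that $I$ is long enough.

\emph{Step 3: iteration.} Let $\sigma_0=[\top\one_{\{h\le0\}}]$, which is a discrete wall since $e\in\cP$. By (a) and Lemma \ref{lem:strip}, $U$ dominates $\sigma_0$ over the middle third of $[0,\ell]$. Step 1 yields a strictly increasing sequence of discrete walls $\sigma_{i+1}=\sigma_i'$. By Lemma \ref{lem:tame}, only finitely many discrete walls equal $\top$ on $\{h\le0\}$ without being equal to $\top$ on $\{h\le H\}$. Some $\sigma_i$ therefore equals $\top$ on $\{h\le H\}$.

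We now apply Step 2 a total of $i$ times, on nested intervals that shrink by a factor $9$ each time. These intervals do not depend on $U$. The sets $X_1,\dots,X_M$ are the sets $X+y$ that occur, and $N$ is the product of the periods.
\end{proof}

\section{Proof of Main Results}
\label{sec:proof}

We keep the setting of \S\ref{sec:fin}. If $\cP\ne\emptyset$, let $Q=\{y\in\R^2:y\cdot e\le1\text{ for all }e\in\cP\}$. Otherwise, let $Q=\{\org\}$. Our droplets are dilations of the convex set
\[
\cD=Q+\{y\in\R^2:|y|\le1\}.
\]
By the rotational symmetry of $\cP$, the set $\cD$ lies between the discs of radius $1$ and $3$ around the origin. For each $e\in\cP$, it has a flat side $\Gamma_e=\{y\in\cD:y\cdot e=2\}$ of positive length, and it contains the rectangle $\Gamma_e-[0,2]e$. We identify subsets of $\R^2$ with the sites that they contain.

\begin{lem}
\label{lem:droplet}
There is $C_*$ such that the following holds for all sufficiently large $r$. Let $U$ be a barrier on $2r\cD$ that equals $\top$ on $r\cD$. Suppose that for each $e\in\cP$ there is a point $z_e\in r\Gamma_e$, at distance at least $C_*$ from the ends of this side, such that $U=\top$ at all sites within distance $C_*$ of $z_e$. Then $U=\top$ on $(r+\frac13)\cD$.
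\end{lem}
\begin{proof}
Let $C_1$ be a constant for Lemma \ref{lem:step} that works for all $e\in\cP$ and both choices of $e^\perp$. Write $\theta=1/(C_1+6)$, and let $C_*$ be at least $2C_1+|k|$ for each of the associated vectors $k$.

Take a site $x\in(r+\frac13)\cD$ outside $r\cD$. Its nearest point $y\in r\cD$ satisfies $x=y+t\nu$, where $0<t\le1$ and $\nu$ is the outer normal at $y$. The disc of radius $r$ with centre $y-r\nu$ lies in $r\cD$. For any fixed $R$ and all large $r$ we hence have
\begin{equation}
\label{eq:cap}
\{z\in\R^2:|z-x|\le R,\ (z-x)\cdot\nu\le-2\}\subset r\cD .
\end{equation}
If $|\nu-e|\ge\theta$ for all $e\in\cP$, then Lemma \ref{lem:free} gives $U_x=\top$.

Suppose instead that $|\nu-e|<\theta$ for some $e\in\cP$. Since $y\cdot\nu\ge z_e\cdot\nu$, we have $2r-6\theta r\le h(x)\le2r+1$. Choose a site $o$ with
\[
h(x)-4<h(o)\le h(x)-3,\qquad |l(o)-l(z_e)|\le|k|,
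\]
and orient $e^\perp$ so that $\ell=l(x)-l(o)\ge0$. We check the hypotheses of Lemma \ref{lem:step} in coordinates centred at $o$.

The two right corners $z$ of the rectangle $[-C_1,\ell+C_1]\times[-1,0]$ satisfy $(z-x)\cdot\nu\le-3+\theta(C_1+5)\le-2$. They hence lie in $r\cD$ by \eqref{eq:cap}. The two left corners lie in the rectangle $r\Gamma_e-[0,2r]e\subset r\cD$. By convexity, $U=\top$ on the whole rectangle. Each site of $[-C_1,0]\times[0,C_1]$ lies either in $r\Gamma_e-[0,2r]e$ or within distance $C_*$ of $z_e$, so $U=\top$ there as well. Finally, $[-C_1,\ell+C_1]\times[0,C_1]$ is contained in $2r\cD$ for large $r$. Lemma \ref{lem:step} now gives $U_x=\top$.
\end{proof}

\begin{prop}
\label{prp:upper}
Let $\beta\in(a,1]$. Suppose that $u(0)\ge\beta\one_Z$, where $Z$ contains each site independently with probability $p>0$. There are an integer $m_0$ and a constant $C$, independent of $p$, such that the solution at $\rho$ has the following properties.
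\begin{itemize}
\item[(i)] Almost surely $u_x(t)\to1$ for every $x$.
\item[(ii)] With high probability, $\log\tau^+\le Cp^{-m_0}$.
\item[(iii)] If $\cP=\emptyset$, then $\tau^+\le p^{-C}$ with high probability.
\item[(iv)] If $\cP\ne\emptyset$, $\beta=1$ and $\alpha(\rho_-)<\infty$, then $\log\tau^+\le Cp^{-\alpha(\rho_-)}$ with high probability.
\end{itemize}
\end{prop}
\begin{proof}
\emph{Step 1: patterns.} Fix a large $r_0$ and write $r_j=r_0+j/3$. Lemma \ref{lem:nucleus} provides a finitely supported subsolution $w<1$ with $w\ge\top$ on $r_0\cD$ and on $B_{C_*+1}$. The solution to $\dot v=g(v;\rho)$ with $v(0)=\beta$ tends to $1$. By \eqref{eq:speed}, there are hence a ball $X_0$ and a time after which $S^\rho_t(\beta\one_{X_0})\ge w$. We write $m_0=|X_0|$, and we associate the subsolution $w$ to the pattern $X_0$.

For (iv) we also use as patterns the sets $X_i$ of Lemma \ref{lem:help}, for each $e\in\cP$ and with $H=C_*+1$. To these we associate the subsolutions $w_{X_i}$. We write $m=\alpha(\rho_-)\ge1$ in case (iv) and $m=m_0$ otherwise.

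For every translate of a pattern that is contained in $Z$, take the corresponding translate of its subsolution. Let $v^0$ be the supremum of all these subsolutions and write $v(t)=S^\rho_tv^0$. By \eqref{eq:crumb} there is a constant $T_0$ with $u(T_0+t)\ge v(t)$. The function $v(t)$ is nondecreasing, so for any finite set $\Lambda$ we have
\[
\int_0^\infty\sum_{x\in\Lambda}F_\rho(v(t))_x\,dt\le|\Lambda|,
\]
with nonnegative summands. In view of Lemma \ref{lem:transfer}, this shows that
\begin{equation}
\label{eq:time}
\pi(v(t))\text{ is a barrier on }\Lambda\text{ for some }t\le|\Lambda|/\eps .
\end{equation}
Similarly, $\pi(v(\infty))$ is a barrier on $\Z^2$.

\emph{Step 2: growth events.} Let $\cE_*$ be the event $X_0\subset Z$, which implies $\pi(v^0)=\top$ on $r_0\cD$. For each $j\ge0$ we define an event $\cE_j$ that supplies the points $z_e$ for Lemma \ref{lem:droplet} at $r=r_j$.

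In cases (i)--(iii), we ask that for each $e\in\cP$ the set $Z$ contains $X_0+z$ for some site $z$ within distance one of the middle third of $r_j\Gamma_e$. In case (iv), we use the highest row with $h\le2r_j$ as the row $h=0$ of Lemma \ref{lem:help}. We place the interval $[0,\ell]$ inside the middle third of $r_j\Gamma_e$, with $\ell$ proportional to $r_j$. For each $e$ and $i$, we ask that $Z$ contains one of the translates of $X_i$ allowed in condition (b) of that lemma. We then take $z_e$ to be the point of $r_j\Gamma_e$ above the midpoint of $J$.

In both cases, Lemma \ref{lem:droplet} gives the following implication. Suppose that $\cE_*,\cE_0,\dots,\cE_{j-1}$ all occur and that $U\ge\pi(v^0)$ is a barrier on $2r_j\cD$. Then $U=\top$ on $r_j\cD$.

The event $\cE_j$ is increasing and depends only on the sites within distance $O(r_j)$ of the origin. It consists of at most $M'$ requirements, with $M'$ independent of $j$. Each requirement is met if $Z$ contains one of at least $c(j+1)$ disjoint sets of $m$ sites. Harris' inequality \cite{Harris} states that increasing events are positively correlated under a product measure. It gives
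\begin{equation}
\label{eq:Ej}
\Prob(\cE_j)\ge\big(1-\exp(-c(j+1)p^m)\big)^{M'} .
\end{equation}
We have $-\sum_{j\ge1}\log(1-\exp(-jz))\le\pi^2/(6z)$ for $z>0$. A second application of Harris' inequality hence yields
\begin{equation}
\label{eq:nucleate}
\Prob\Big(\cE_*\cap\bigcap_{j\ge0}\cE_j\Big)\ge p^{m_0}\exp(-Cp^{-m})\ge\exp(-C_2p^{-m}).
\end{equation}

\emph{Step 3: conclusions.} By ergodicity, some translate of the event in \eqref{eq:nucleate} occurs almost surely. We then have $\pi(v(\infty))\equiv\top$. The equilibrium $v(\infty)$ thus lies above the constant $1-\eta>a$, so it equals $1$ by comparison. This proves (i).

For (ii) and (iv), write $L=\exp(C_2p^{-m})$ and $j_1=\lceil p^{-3m}\rceil$. Among the translates of $\cE_*\cap\bigcap_{j<j_1}\cE_j$ by vectors in $B_L$, we can find at least $cL^2/j_1^2$ independent ones. By \eqref{eq:nucleate}, one of them occurs with high probability, say with centre $z$. By \eqref{eq:Ej}, the probability that some translate of some $\cE_j$ with $j\ge j_1$ by a vector in $B_L$ fails is at most
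\[
CL^2\sum_{j\ge j_1}\exp(-cjp^m)\le Cp^{-m}\exp\big(2C_2p^{-m}-cp^{-2m}\big),
\]
which tends to zero. With high probability, all the growth events centred at $z$ therefore occur.

Choose $j$ with $L\le r_j\le L+1$. The droplet $z+r_j\cD$ contains $\org$, and $z+2r_j\cD$ is contained in $\Lambda=B_{10L}$. By \eqref{eq:time} and Step 2, we have $v_\org(t)\ge\top>a$ for some $t\le|\Lambda|/\eps$. Since $v$ is nondecreasing, we obtain $\tau^+\le T_0+|\Lambda|/\eps=O(L^2)$, as desired.

If $\cP=\emptyset$, the events $\cE_j$ impose no condition. With high probability, some translate of $\cE_*$ occurs within distance $L=p^{-m_0}$ of $\org$. The same argument gives $\tau^+=O(L^2)$, which proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fate}]
For (i), choose $\beta>a$ with $\Prob(u_\org(0)\ge\beta)>0$ and any $\rho_-\in(\ri,\rho)$. Then apply Proposition \ref{prp:upper}(i) with $Z=\{x:u_x(0)\ge\beta\}$. Item (ii) was obtained in Proposition \ref{prp:sub}.
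\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:time}]
Let $\rho'\in(\ri,\rmax)$. By Lemma \ref{lem:wall} and Proposition \ref{prp:dirs}, there is a flat wall in a rational direction at $\rho'$. It absorbs the empty set, so $\alpha(\rho')\ge1$. Now suppose that some such wall absorbs every set of $m$ sites, and pick $\rho\in(\ri,\rho')$. Comparing Proposition \ref{prp:lower} with Proposition \ref{prp:upper}(ii) at $\rho$, we find $m+1\le m_0$. Hence $\alpha(\rho')$ is finite.

For (i), take $\rho_-\in(\rmax,\rho)$, so that $\cP=\emptyset$, and apply Proposition \ref{prp:upper}(iii). With high probability there is no seed within distance $p^{-1/3}$ of $\org$, so the lower bound follows from \eqref{eq:speed}.

For (ii), recall that $\alpha$ is monotone and integer-valued. We can hence pick $\ri<\rho_-<\rho<\rho'<\rmax$ with $\alpha(\rho_-)=\alpha(\rho-)$ and $\alpha(\rho')=\alpha(\rho+)$. The lower bound is Proposition \ref{prp:lower} with $m=\alpha(\rho')-1$. The upper bound follows from items (iii) and (iv) of Proposition \ref{prp:upper}. The function $\alpha$ has only finitely many jumps on each compact subinterval of $(\ri,\rmax)$, which gives the last assertion of (ii).

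Item (iii) was obtained in Proposition \ref{prp:sub}.
\end{proof}

\section{The Cubic Nonlinearity}
\label{sec:cubic}

We now return to \eqref{eq:cubic}, which satisfies (Hg) with $\bar\rho=\frac12$. Large values of $\kappa$ correspond to weak coupling.

\begin{proof}[Proof of Theorem \ref{thm:cubic}]
Let $\sigma$ equal $1$ on the half-plane $\{x\cdot e\le0\}$ and $s=a/2$ elsewhere. At a site outside the half-plane that has $j$ neighbours inside it, we compute
\[
F_\rho(\sigma)_x=(1-s)\big(j-\tfrac14\kappa a^2\big).
\]
We always have $j\le2$, and $j\le1$ if $e$ is an axis direction. By Lemma \ref{lem:wall}, all directions are pinned if $\kappa a^2\ge8$, and the axis directions are pinned if $\kappa a^2\ge4$.

For the converse, write $\theta=\kappa^{-1/2}$ and suppose that $\kappa a^2\le4j-\delta$ with $j\in\{1,2\}$. We claim that for large $\kappa$,
\begin{equation}
\label{eq:flip}
j(1-\theta)-4v+g(v;\rho)>0,\qquad 0\le v\le1-\theta .
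\end{equation}
Note that $a\le3\theta$. On $[0,a]$ we have $g\ge-\kappa a^2/4$, so the left-hand side is at least $\delta/4-14\theta$. On $[a,\frac18]$ it is at least $\frac12-\theta$. On $[\frac18,1-\theta]$ we have $g\ge\sqrt\kappa/128>4$. This proves \eqref{eq:flip}. It shows that a supersolution is at least $1-\theta$ at each site that has $j$ neighbours with values at least $1-\theta$.

Suppose that $\Phi$ solves \eqref{eq:front}, and let $\xi$ be slightly larger than $\sup\{\Phi\ge1-\theta\}$. Then $\Phi(\xi)<1-\theta$, while $\Phi(\xi-|e_i|)\ge1-\theta$ for each nonzero component $e_i$ of $e$. This contradicts \eqref{eq:flip} if $\kappa a^2\le4-\delta$. It also contradicts \eqref{eq:flip} if $\kappa a^2\le8-\delta$ and $e$ is not an axis direction.

It remains to show that $\alpha=1$ in case (ii). Flat walls exist, so $\alpha\ge1$. Any flat wall $\sigma$ faces an axis direction, by Lemma \ref{lem:wall}. Pick a site $x$ in the first row on which $\sigma<1-\theta$. By \eqref{eq:flip} with $j=2$ and $v=1-\theta$, we have $g(1-\theta;\rho)>2(1-\theta)$, and in fact $g(1-\theta;\rho)>4$ as computed above. Hence $(1-\theta)\one_{\{x\}}$ is a subsolution.

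A supersolution $U\ge\sigma$ that lies above $S^\rho_t\one_{\{x\}}$ therefore has $U_x\ge1-\theta$. Applying \eqref{eq:flip} with $j=2$ to one site after another, we find $U\ge1-\theta$ on the entire row of $x$. Thus $\sigma$ does not absorb $\{x\}$, and $\alpha=1$. The final assertions of the theorem now follow from Theorem \ref{thm:time}.
\end{proof}

\section{Discussion}
\label{sec:dis}

We have shown that the pinning thresholds of planar fronts determine whether sparse random data invade under \eqref{eq:lde}, and whether the time required is polynomial or exponential in a power of $1/p$. The exponent $\alpha$ is determined by the response of finitely many pinned directions to finite groups of seeds. Several questions remain open.

Our method pays for errors with small changes in $\rho$. It hence does not decide the outcome at $\rho=\ri$ or the time scale at $\rho=\rmax$. At a jump of $\alpha$, it only places $\log\tau^\pm$ between the two neighbouring powers of $p$. We have also not shown that $p^\alpha\log\tau^\pm$ converges, as one might expect from \cite{Hol}.

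The theorems hold for every nonlinearity that satisfies (Hg), but some of the three regimes may be empty. We have verified that they all occur for the cubic at weak coupling. It would be interesting to know whether $\ri<\rmax$ holds whenever $\rmax>0$. This would complement the results on crystallographic pinning in \cite{CMPVV,HMP}.

Finally, the proof of invasion uses the dimension in an essential way. In the plane, a step on a rational wall is a point defect, and Lemma \ref{lem:step} follows by joining such defects into a staircase. On $\Z^3$ the steps are curves, and the different partial steps that make up one lattice layer could be pinned in different directions. We do not know whether planar fronts still determine the fate of random data in that setting.

\end{document}
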